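\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6.5in,9in},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\bu{\mathbf u}
\newcommand\bv{\mathbf v}
\newcommand\x{\mathbf x}
\newcommand\y{\mathbf y}
\newcommand\fd{\mathfrak d}
\newcommand\fx{\mathfrak x}
\newcommand\qq{\mathsf q}
\newcommand\HL{\widehat{\mathit{HL}}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\res{res}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\dv{div}

\begin{document}
\title{Combinatorial link Floer homology at every root of unity}
\author{Claude}
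\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu, Ozsv\'ath, Szab\'o and Thurston proved that the filtered grid complex, with integer coefficients, is a link invariant. We show that this is the case $N=2$ of a theorem which holds for all $N\ge2$. To a grid diagram we associate a filtered complex over a polynomial ring with $N-1$ variables for each link component, and we prove that its filtered homotopy type over $\Z$ is a link invariant. For $N=2$ it is the grid complex, signs included. In general the role of the Alexander polynomial is played by the $N$th colored Alexander invariant.
\end{abstract}
\maketitle

\section{Introduction}

Knot and link Floer homology \cite{OS,Ra,OSlinks} were first defined by counting holomorphic disks. In \cite{MOS} they were computed from a grid diagram $G$, by a complex $C^-(G)$ whose differential counts empty rectangles. Signs, and a direct proof of invariance, came next.

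\begin{theorem}[Manolescu--Ozsv\'ath--Szab\'o--Thurston \cite{MOST}]\label{thm:MOST}
If $G$ represents an oriented $\ell$-component link, the filtered quasi-isomorphism type of $C^-(G)$ over $\Z[U_1,\dots,U_\ell]$ depends only on the link.
\end{theorem}

Later work made this invariant natural \cite{JTZ,AM} and constructed a spectrum from the grid \cite{MS}. These are refinements of one and the same homology theory, whose Euler characteristic is the Alexander polynomial. That polynomial is the case $N=2$ of the invariants of Akutsu, Deguchi and Ohtsuki \cite{ADO}. Our aim is to extend all of Theorem~\ref{thm:MOST}, with its integer coefficients, module structure and multi-filtration, to every $N$.

We begin with the complex. Let $G$ be a toroidal grid diagram of grid number $n$, with horizontal circles $\alpha_i$ and vertical circles $\beta_j$. Row $i$ lies just above $\alpha_i$, and column $j$ just to the right of $\beta_j$. Fix $N\ge2$, and put
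\[ m=N-1,\qquad k=nm. \]
A polynomial in $z$ is \emph{generic} if its coefficients are independent variables. Give each marking $p$ a \emph{weight} $U_p(z)$. The weight of an $O$ is \emph{long}: a generic polynomial $\sum_{l<m}U_{O,l}z^l$. The weight of an $X$ is \emph{short}: a single variable. Let $B$ be the polynomial ring over $\Z$ on all these variables. Let $q_j$ and $q_i'$ be the products of the weights in column $j$ and in row $i$.

Attach generic monic polynomials $P_j$ and $P_i'$ of degree $m$ to $\beta_j$ and $\alpha_i$. To adjoin a polynomial to a ring, or to set it to zero there, will mean to do so with its coefficients. Put
\[
L(P)=\begin{pmatrix}P&-1\\1&0\end{pmatrix},\qquad D(q)=\begin{pmatrix}1&0\\0&q\end{pmatrix},\qquad
M=L(P_1)D(q_1)\cdots L(P_n)D(q_n),
\]
and define $M'$ likewise from the $P_i'$ and $q_i'$. Then $\det M=\det M'$. Let
\[ \Gamma=B[P_1,\dots,P_n,P_1',\dots,P_n']/(\tr M-\tr M'). \]
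The entry $M'_{21}$ is monic of degree $k-m$. Modulo it, $M_{11}'$ is an eigenvalue of $M'$, and hence of $M$. Let $\cK$ be the cokernel of $M-M'_{11}$ acting on $(\Gamma[z]/M'_{21})^2$, and set
\begin{equation}\label{eq:M}
\cM(G)=\Hom_\Gamma\bigl(\Lambda_\Gamma^{k-m}\cK,\Gamma\bigr).
\end{equation}
We will see that this module is free over $B[P_1,\dots,P_n]$. Its generators place $m$ points on each circle of the grid.

The differential comes from a Koszul factorization. For sequences $\bu,\bv$ of length $r$ in a ring $R$, let $K(\bu;\bv)$ be $\Lambda^*R^r$ with the operator $\partial=\iota_\bu+\bv\wedge$. Its square is $\sum u_lv_l$. Write $[z^d]$ for a coefficient in an expansion at $z=\infty$. For $1\le j\le n$ and $0\le l<m$, put
\[
u_{jl}=[z^l](P_j-P_j'),\qquad v_{jl}=[z^{-N}]\frac{z^l}{P_j'}\prod_{i>j}\frac{P_i}{P_i'},\qquad
w=\sum u_{jl}v_{jl}=[z^{-N}]\prod_j\frac{P_j}{P_j'} .
\]
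The $u_{jl}$ and $v_{jl}$ are coordinates on $\Z[P_1,\dots,P_n']$. Since
\begin{equation}\label{eq:trace}
\tr M=P_1\cdots P_n\Bigl(1-z^{-N}\sum_j[z^{m-1}]q_j+O(z^{-N-1})\Bigr),
\end{equation}
we have $w=[z^{m-1}](\sum q_j-\sum q_i')$ in $\Gamma$. Now set the weights of all $X$'s on the $i$th component equal to one variable $V_i$. Then $w=0$, and we obtain a complex
\[ \cC_N(G)=\cM(G)\otimes_{\Z[P_1,\dots,P_n']}K,\qquad K=K(\bu;-\bv). \]

Give $z$ degree $1$. Declare the $P_j$ and $P'_i$ to be homogeneous of degree $m$, the weight of an $O$ of degree $2m$, and the $V_i$ of degree $0$. The differential then has degree $N/2$. It preserves Alexander gradings $A_1,\dots,A_\ell$, where $A_i(V_i)=1$, $A_i(U_{O,l})=-1$ for $O$ on the $i$th component, and $A_i$ vanishes on all other variables. Setting $V_i=1$ turns the $A_i$ into filtrations. We call the resulting filtered complex $C_N^-(G)$. Overall grading shifts are ignored until they are fixed in Remark~\ref{rem:abs}.

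\begin{theorem}\label{thm:main}
Let $G$ represent an oriented $\ell$-component link $\vec L$, and choose a marking $O_i$ on each component. For every $N\ge2$, the graded homotopy type of $\cC_N(G)$ over
\[ \Z[U_{O_i,l},V_i : 1\le i\le\ell,\ 0\le l\le N-2] \]
is an invariant of $\vec L$. Hence so is the filtered homotopy type of $C^-_N(G)$ over $\Z[U_{O_i,l}]$.
\end{theorem}

\begin{theorem}\label{thm:two}
The complex $C_2^-(G)$ is filtered homotopy equivalent over $\Z[U_1,\dots,U_n]$ to the complex $C^-(G)$ of \cite{MOST}, with Maslov grading $-\deg$.
\end{theorem}

As in the case $N=2$, there are simpler versions. Set all $V_i$ and all $U_{O_i,l}$ to zero in $\cC_N(G)$, and let $\HL_N(\vec L)$ be the homology. This is a finitely generated abelian group, and its Euler characteristic is the $N$th colored Alexander invariant (Theorem~\ref{thm:ado}). It follows that the new complexes are not determined by knot Floer homology (Remark~\ref{rem:example}).

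Several ingredients come from elsewhere. The matrix $M$ is the monodromy of a periodic Toda chain, and \eqref{eq:M} is a form of the Poincar\'e sheaf of its spectral curve; compare \cite{Ar}. Koszul factorizations are used as in \cite{KR}. The rings $J$ below are Coulomb branches \cite{BFN}. Proposition~\ref{prop:CM} is an integral form, with more general weights, of a property of Webster's noncommutative resolutions \cite{We}. Related work includes intersection models for the colored Alexander invariants \cite{An}, categorifications of colored Jones polynomials at prime roots of unity \cite{QRSW}, and the Floer-theoretic approach to Lie superalgebra invariants in \cite{ALR}.

Section~\ref{sec:prop} develops the algebra, and Section~\ref{sec:inv} proves Theorem~\ref{thm:main}. In Section~\ref{sec:two} we recover the rectangles and their signs. Section~\ref{sec:ado} computes the Euler characteristic.

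\section{Properties of the complex $\cC_N(G)$}\label{sec:prop}

\subsection{Algebraic preliminaries}

We use at once all gradings for which $\deg z=1$ and the polynomials and equations at hand are homogeneous. Maps are homogeneous for all of them. A grading is \emph{positive} if every variable has positive degree. We write MCM for maximal Cohen--Macaulay. Local arguments take place in strict henselizations, where monic polynomials factor according to their distinct roots.

A \emph{factorization} of a ring element $f$ is a $\Z/2$-graded module with an odd operator $\partial$ satisfying $\partial^2=f$. On $K(\bu;\bv)\cong K(\bv;\bu)$, all $u_l$ and $v_l$ are null-homotopic. A quasi-isomorphism of free complexes over a polynomial ring is a homotopy equivalence.

\begin{lemma}\label{lem:tot}
Let $E=E_0\oplus\dots\oplus E_r$ be a complex whose differential has components $\partial_-,\partial_0,\partial_+$ changing the index by $-1,0,1$. If $\partial_-$ is exact except at $E_0$, then $E\to E_0/\partial_-E_1$ is a quasi-isomorphism. In particular, a complex $F\otimes K(\bu;\bv)$ is quasi-isomorphic to $F/\bu F$ when $\bu$ is $F$-regular.
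\end{lemma}
\begin{proof}
The lowest component of a cycle in the kernel is a $\partial_-$-boundary. Subtract the corresponding boundary, and repeat.
\end{proof}

\begin{lemma}\label{lem:acyc}
Let $0\to E_r\to\dots\to E_0$ be a complex of MCM modules over a Cohen--Macaulay ring $R$. Suppose its homology is killed by an ideal $I$ of pure codimension $r$. Then it resolves an MCM module over $R/I$.
\end{lemma}
This is the acyclicity lemma of Peskine and Szpiro, together with the depth lemma; see \cite{BH}.

\begin{lemma}\label{lem:kn}
Let $R=R_0[\bu,\bv]$ be a positively graded polynomial ring over $\Z$, and $w=\sum u_lv_l$. For a finitely generated $R/(w)$-module $F$, the complex $F\otimes K(\bu;-\bv)$ is quasi-isomorphic to a finite free complex over $R_0$, called the \emph{reduction} of $F$.
\begin{enumerate}
\item[(a)] Another coordinate system on $\Z[\bu,\bv]$ in which $w$ has this form gives a homotopy equivalent Koszul factorization.
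\item[(b)] If $F$ is MCM over a complete intersection quotient $\Gamma$ of $R/(w)$, then the reductions of $F$ and $\Hom_\Gamma(F,\Gamma)$ are dual over $R_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is Kn\"orrer periodicity \cite{Kn}; we recall why it holds over $\Z$. Replace $F$ by the finite free factorization representing it in the singularity category \cite{Or}. A change of basis identifies $K(\bu;\bv)\otimes K(\bu';-\bv')$ with the factorization $K(\bu-\bu',\bv-\bv';\bv,\bu')$ of the diagonal. So reduction is an equivalence, with inverse $-\otimes K(\bu;\bv)$. In (a), the two factorizations therefore differ by an invertible complex of abelian groups, which is a shift. For (b), $\Hom_\Gamma(F,\Gamma)$ is a shift of $R\Hom_{R/(w)}(F,R/(w))$. This duality transposes factorizations, and $K(\bu;\bv)$ is self-dual.
\end{proof}

\subsection{Admissible modules}

We will compare grid diagrams by replacing part of the product $M$ with a universal matrix. Consider markings $1,\dots,r$ with generic weights, and put $Q_{\le e}=U_1\cdots U_e$ and $Q=Q_{\le r}$.

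Let $g$ be a $2\times2$ matrix over $S[z]$, where $S$ is a normal domain. Assume $\det g=Q$, and that $g_{11}$ is monic of degree $d$ and generically coprime to $Q$. Let $\tilde S$ be the splitting algebra of $g_{11}$, in which $g_{11}=\prod(z-x_\nu)$. It is free of rank $d!$ over $S$. For $\theta\in\{0,\dots,r\}^d$, let $T_\theta(g)$ be the reflexive hull, over $S$, of the ideal
\[ \prod_\nu\bigl(g_{21}(x_\nu),\,Q_{\le\theta_\nu}(x_\nu)\bigr)\subset\tilde S . \]
Call a point of $\operatorname{Spec}S$ \emph{special} if two weights vanish at the same root $x$ of $g_{11}$. Call it \emph{bad} if in addition $g_{12}(x)=g_{21}(x)=0$. Away from bad points,
\[ (g_{21},Q_{\le e})\,(g_{12},Q_{\le e})=(Q_{\le e})\quad\text{in }S[z]/g_{11}. \]
So there these ideals are invertible, and $T_\theta(g)$ is locally free and commutes with base change. Let $g^\dagger$ be the transpose of $g$ with its off-diagonal signs changed. The same identity shows that $T_\theta(g^\dagger)$ is dual to $T_\theta(g)$ away from bad points. Note that $\dagger$ fixes $L(P)$ and $D(q)$.

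We need two elementary facts.
\begin{enumerate}
\item[(E1)] Let $f\in S[z]$ be monic, and let $\fd$ be an invertible ideal of $S[z]/f$. Then $\Lambda^j_S\fd$ is an invertible module over the algebra of factorizations $f=f^+f^-$ with $\deg f^+=j$. Its pullback to the splitting algebra is $\prod_{\nu\le j}\fd(x_\nu)$, and this is a direct sum of shifted copies of it. For $\fd=(1)$ see \cite{LT}; in general $\fd$ is principal locally on $S$.
\item[(E2)] Let $f=(z-x_1)(z-x_2)$, and let $x_0,u\in S$ with $u\neq0$ and $f(x_0)\in(u)$. The ideal $(u,x_1-x_0)$ of the splitting algebra is free over $S$, with basis $u,\,x_1-x_0$. Its product with $(u,x_2-x_0)$ equals $(u)$ away from the locus $u=x_1-x_2=0$.
\end{enumerate}

The universal matrix of size $d$ is
\[ h=\begin{pmatrix}P&-b\\a&-c\end{pmatrix}\quad\text{over}\quad J=J_d=B[P,a,b]/(ab-Q\bmod P). \]
Here $P$ is generic monic of degree $d$, the polynomials $a,b$ are generic of degree $<d$, and $c=(ab-Q)/P$. For $d=0$ this means $h=D(Q)$. We write $T_\theta=T_\theta(h)$.

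The fibers of $J$ over $B[P]$ have dimension $d$, as one sees by stratifying by $\gcd(a,P)$. So $J$ and $\tilde J$ are complete intersections, flat over $B[P]$ and $B[x_1,\dots,x_d]$ respectively. They are smooth over these rings where $P$ and $Q$ are coprime. Where $P$ has simple roots they are given locally by
\begin{equation}\label{eq:toric}
y_\nu y_\nu'=Q(x_\nu),\qquad y_\nu=a(x_\nu),\quad y_\nu'=b(x_\nu).
\end{equation}
It follows that both are normal domains, that special points have codimension $\ge2$, and that bad points have codimension $\ge3$.

\begin{prop}\label{prop:CM}
Each $H=\Hom_J(T_\theta,T_{\theta'})$ is an MCM module over $J$.
\end{prop}
\begin{proof}
\emph{Step 1: $H$ is free over $B[P]$.} Let $\mathbb F$ be the fraction field of $B[x_1,\dots,x_d]$. Generically $\tilde J$ is $\mathbb F[y_1^{\pm1},\dots,y_d^{\pm1}]$. The group $W=\Z^d\rtimes\mathfrak S_d$ acts on it by multiplying with monomials and permuting indices. By Galois theory, $H\subset\bigoplus_{\sigma\in W}\mathbb F\sigma$.

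Put $D_{p\nu}=\min(\dv y_\nu,\dv U_p(x_\nu))$, so that $\dv y_\nu=\sum_pD_{p\nu}$. For generic $\vartheta\in\mathbb R^d$, let $T(\vartheta)$ be the fractional ideal of functions with divisor at least
\[ \sum_{p,\nu}\bigl\lceil\vartheta_\nu-\tfrac p{r+1}\bigr\rceil D_{p\nu}. \]
These modules include the $T_\theta$, and $\sigma T(\vartheta)=T(\sigma\vartheta)$. So we may take $H=\Hom(T(\vartheta),T(\vartheta'))$ with $\vartheta,\vartheta'$ in the fundamental alcove.

Define $\psi_\sigma\in H$ by applying $\sigma$ and then following the segment from $\sigma\vartheta$ to $\vartheta'$. Whenever the coefficient of $D_{p\nu}$ increases, multiply by $U_p(x_\nu)$. Whenever the segment crosses a wall $\vartheta_\nu-\vartheta_\mu\in\Z$, with reflection $s$, apply $(1-s)/(x_\nu-x_\mu)$. This operator preserves the module attached to the crossing point. We get
\[ \psi_\sigma=(U_\sigma/\Delta_\sigma)\,\sigma+\text{terms of smaller length}, \]
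where $U_\sigma$ and $\Delta_\sigma$ are the products of the weights and denominators met on the way. So the $\psi_\sigma$ span a free $B[x_1,\dots,x_d]$-submodule of $H$. It suffices to check that this is all of $H$ at each height one prime of $B[P]$.

Off the discriminant, $H$ is the direct sum of the modules $H\cap\mathbb F\sigma$. By \eqref{eq:toric} these are generated by the $U_\sigma\sigma$. On the discriminant the weights are units, so $H=\operatorname{End}_J\tilde J$. This algebra is generated by the $x_\nu$, the divided difference operators, and the coefficients of $a$ and $b$. Those coefficients are combinations of iterated divided differences of $y_1$ and $Q(x_1)/y_1$. Hence $H$ lies in the localized affine nil Hecke algebra. The standard basis of that algebra \cite{KK} is triangular with leading terms $\pm\Delta_\sigma^{-1}\sigma$. In both cases the $\psi_\sigma$ span.

\emph{Step 2: depth.} The ring $J$ and the basis $\psi_\sigma$ depend only on the weights modulo $P$. So $H$ is obtained by base change, over $\Z[P]$, from the case of generic \emph{monic} weights of large degree. By flatness it suffices to treat that case. There $Q\ne0$ at every point.

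Suppose $\mathfrak p$ is a minimal prime at which $H$ is not MCM. Let $\mathsf b$ and $\mathsf c$ be the heights of its contractions to $B$ and $B[P]$, and let $\mathsf c+\mathsf f\ge3$ be its own height. Both $H$ and $H^*=\Hom(T_{\theta'},T_\theta)$ have depth $\ge\mathsf c$ at $\mathfrak p$. Local duality shows that $H^i_{\mathfrak p}(H)$ is dual to $H_{\mathfrak p}^{\mathsf c+\mathsf f+1-i}(H^*)$ for $2\le i<\mathsf c+\mathsf f$, as in \cite{HO}. Hence $\mathsf c\le\mathsf f+1$.

Let $d'$ be the degree of $\gcd(P,a,b)$ at $\mathfrak p$. The group of units modulo $P$ acts by $(a,b)\mapsto(\gamma a,\gamma^{-1}b)$. It preserves the non-MCM locus, and its orbit at $\mathfrak p$ has dimension $d-d'$. So $\mathsf f\le d'$. The gcd divides $Q$, so $\mathsf c\ge\mathsf b+d'$. Finally $\mathfrak p$ is bad, so $\mathsf b\ge1$. All these inequalities must be equalities. Thus $Q$ has just one multiple root $x$, which is a simple root of two weights $U_p,U_{p'}$ with $p<p'$. Moreover $P/\gcd(P,a,b)$ is coprime to $Q$.

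If $x$ is a simple root of $P$, then $J$ is locally flat over the hypersurface $yy'=U_pU_{p'}$. There $H$ is a sum of copies of the MCM ideals $(1)$, $(y,U_p)$ and $(y,U_{p'})$. Otherwise $x$ is a double root of $P$, and $a,b$ vanish doubly there, so $c(x)\ne0$. Let $x_0$ be the root of $U_p$ near $x$. Then $P(x_0)\in(a(x_0))$, and (E2) with $u=a(x_0)$ shows that every $T_\theta$ is locally free. Both cases contradict the choice of $\mathfrak p$.
\end{proof}

Let $S$ be a polynomial ring over $J$. Call an $S$-module \emph{admissible} if it is a summand of a finite sum of shifts of the modules $T_\theta\otimes_JS$. The next lemma is a Grothendieck--Lefschetz argument; compare \cite{Ko}.

\begin{lemma}\label{lem:lef}
Let $S[s]=S[s_1,\dots,s_e]$ be positively graded, and let $F$ be a finitely generated reflexive $S[s]$-module. Let $\Omega$ be an open cone in $\{s=0\}$ whose complement there has codimension $\ge3$. Suppose that $F$ is locally free at the points of $\Omega$, and that $F|_\Omega$ has a filtration whose quotients are restrictions of admissible modules $F_i$. Then $F\cong(\bigoplus F_i)[s]$, and the filtration extends to a split filtration of $F/sF$.
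\end{lemma}
\begin{proof}
Remove the bad points from $\Omega$, and put $F'=\bigoplus F_i$. Proposition~\ref{prop:CM} gives $H^1(\Omega,\mathcal End\,F')=0$. So the filtration splits, and the isomorphism $F|_\Omega\cong F'|_\Omega$ extends to every order in $s$. Taking sections gives compatible maps $F\to F'[s]/(s)^l$. By positivity these define a map $F\to F'[s]$, which is invertible at the points of $\Omega$. The locus where it is not invertible is a cone meeting $\{s=0\}$ in codimension $\ge3$. It therefore has codimension $\ge3$. Both modules are reflexive, so the map is an isomorphism.
\end{proof}

\begin{prop}\label{prop:mult}
Let $q$ be a product of weights of new markings, inserted anywhere in the ordering. Let $P_0$ be a new generic monic polynomial of degree $m$. Then $T_\theta(g)$ is admissible for $g=D(q)h$, $hD(q)$, $L(P_0)h$ and $hL(P_0)$. For nondecreasing $\theta$,
\begin{align}
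T_\theta(D(q)h)&=\prod_\nu\prod_{p\text{ new},\,p\le\theta_\nu}U_p(x_\nu)\cdot T_\theta,\label{eq:D}\\
T_\theta(L(P_0)h)&\cong\bigoplus_{|I|=m}T_{\theta|I^c}\otimes\Z[x_\nu:\nu\in I].\label{eq:L}
\end{align}
On the right of \eqref{eq:D}, $T_\theta$ is formed without the new markings. In \eqref{eq:L}, $P_0=\prod_{\nu\in I}(z-x_\nu)$, and the summand is raised in degree by $\inv(I)=\#\{\mu<\nu:\mu\notin I,\ \nu\in I\}$.
\end{prop}
\begin{proof}
Equation \eqref{eq:D}, and the equality $T_\theta(hD(q))=T_\theta$, are clear in codimension one. The case $hL(P_0)$ follows from $L(P_0)h$ by applying $\dagger$ and dualizing.

For $L(P_0)h$, put $S=J[P_0]$ and $f=P_0P-sa$. Take $\deg a=d$, $\deg s=m$, and the weights of large degree; this grading is positive. Let $F$ be the reflexive hull of $\prod_\nu(P,a,Q_{\le\theta_\nu})(x_\nu)$ in the splitting algebra of $f$. Off the special points, its fiber at $s=1$ is $T_\theta(L(P_0)h)$.

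At $s=0$ the splitting algebra has one component for each set $I$ of roots of $P_0$. Filter it by supports, with larger $\inv(I)$ in the submodules. This is the filtration of the equivariant cohomology of the flag variety by the orbits of a parabolic subgroup. The piece for $I$ is the tensor product of the splitting algebras of $P_0$ and $P$, times the Euler class $\prod(x_\nu-x_\mu)$ over the pairs counted by $\inv(I)$.

Filter $F/sF$ in the same way. We claim that $F$ and the quotients are locally free at every point of $\operatorname{Spec}S$ of codimension $\le2$. Consider the ideal $(P,a,Q_{\le e})$ near a root $x$ of $f$. It is trivial unless $P(x)=a(x)=0$. If $P_0(x)\ne0$, it equals $(a,Q_{\le e})$ and $a(b-sc/P_0)=Q$. It is then invertible, because the point is not bad.

There remains the case $P_0(x)=P(x)=a(x)=0$. The point then lies over a codimension one point of $\operatorname{Spec}J$. So $x$ is a simple root of $P$ and of $P_0$, only one weight vanishes at $x$, and $b(x)\ne0$. Let $x_0$ be the root of $P$ near $x$, and put $u=a(x_0)$. The ideal is $(1)$ or $(u,z-x_0)$, and $f(x_0)=-su$. By (E2), $F$ is either invertible over the splitting algebra or free with basis $u,\,x_\nu-x_0$. Here $\nu$ is the larger of the two indices near $x$. At $s=0$ the element $x_\nu-x_0$ generates the submodule supported where $\nu\in I$, which is the component with larger $\inv$. This proves the claim.

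The quotients are therefore determined in codimension one, where they are the summands of \eqref{eq:L}. Now apply Lemma~\ref{lem:lef} and set $s=1$.
\end{proof}

A \emph{chain} is a matrix $g$ obtained from $h$ by a sequence of the multiplications in Proposition~\ref{prop:mult}. We require the off-diagonal entries to have smaller degree than the upper left entry at each stage. All chains below satisfy this, because the columns they contain have $\deg_zq<m$.

The special points of a chain have codimension $\ge2$. If only factors $L$ are used, its bad points have codimension $\ge3$. Both facts follow by induction: the defining conditions for $L(P_0)g$ either imply those for $g$ or impose a condition on $P_0(x)$.

A chain over $S$ defines a ring map $\phi\colon J_{d'}\to S$. Let $\phi^\star F$ be the module of sections of the pullback of $F$ over the non-special points. By Proposition~\ref{prop:mult}, $\phi^\star$ takes admissible modules to admissible modules.

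\subsection{A resolution of the rows}

We need two variants of the weights on $G$. In case (I) we allow additional short markings. In case (II) we instead make the $X$ of the last column long. Definition \eqref{eq:M} applies to both.

Keep $M'$, and replace $M$ by a universal matrix as follows.
\begin{enumerate}
\item[(I)] Call all markings \emph{inner}. Put $J=J_{k-m}$, $\tilde h=h$ and $S=J[P_1]$.
\item[(II)] Call the two markings of the last column \emph{outer}, and the others inner. Put $J=J_{k-2m}$ and $\tilde h=hL(P_n)$. Let $S$ be $J[P_1,P_n]$ with the outer weights adjoined.
\end{enumerate}
In each case $J$ is formed from the inner markings, ordered by rows from the bottom. Write $q_i'=\rho_i\epsilon_i$, with $\rho_i$ inner and $\epsilon_i$ outer. Put $\epsilon=\prod\epsilon_i$ and $M=L(P_1)\tilde hD(\epsilon)$.

In this subsection $P,a,b$ denote the entries of $\tilde h$. In both cases $S$ is defined by the single congruence $ab\equiv Q\bmod P$. In case (II) the polynomial $b$ is monic of degree $k-2m$, and $P_n$ and $h$ are recovered by dividing $P$ by $b$.

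Define $\Gamma$ and $\cK$ as before. The ring $\Gamma$ is finite and free over $S$, since the leading forms of the coefficients of $\tr M'$ are those of $\prod P_i'$. At points where $M(x)$ is scalar for no $x$, the module $\cK$ is invertible over $\Gamma[z]/M'_{21}$. There $\det\cK=\Lambda^{k-m}\cK$ is a line bundle, compatible with base change. We call this the \emph{non-scalar locus}.

Let $[i,j]$ be the upper left entry of $L(P_i')D(q_i')\cdots L(P_j')$, with $[i,i-1]=1$ and $[i,i-2]=0$. Put $P'=[2,n]$, $a'=q_1'[3,n]$ and $b'=q_n'[2,n-1]$. Then $M'_{21}=P'$, and
\[ \tr M=P_1P-a-\epsilon b,\qquad \tr M'=P_1'P'-a'-b'. \]
With $Q_i=\rho_1\cdots\rho_{i-1}$, define
\[ e_i=Q_i\,[i+1,n]-\epsilon_i\cdots\epsilon_n\,b\,[2,i-1]\qquad(1\le i\le n), \]
and put $e_{n+1}=-be_1$. The three-term recurrences for $[i,j]$ give
\begin{equation}\label{eq:rec}
\begin{gathered}
P_i'e_i=\rho_{i-1}e_{i-1}+\epsilon_ie_{i+1}\quad(2\le i\le n),\\
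e_1=P',\qquad \epsilon_1e_2=a'-\epsilon b,\qquad \rho_ne_n=Q-bb'.
\end{gathered}
\end{equation}
Let $\mathcal I=(P,\,a-b',\,e_2,\dots,e_n)\subset\Gamma[z]/P'$. Let $\fx\subset\Gamma$ be the ideal generated by the coefficients of the remainders of these polynomials modulo $P'$.

\begin{prop}\label{prop:res}
There is a complex $\cL_{k-m}\to\dots\to\cL_1\to\cL_0=\Gamma$ of $\Gamma$-modules, admissible over $S$, with the following properties.
\begin{enumerate}
\item[(a)] On the non-scalar locus, $\cL_{k-m}\cong(\det\cK)^{-1}$.
\item[(b)] The image of $\cL_1$ is $\fx$, and $\fx$ acts null-homotopically.
\item[(c)] Let $\hat K$ be the factorization $K$, formed with new generic polynomials $\hat P_1,\dots,\hat P_n$ in place of $P_1,\dots,P_n$, and with the $P_i'$ in any order. For $j<k-m$, there is an odd $S[\hat P_1,\dots,\hat P_n]$-linear operator $H$ on $\cL_j\otimes_{\Z[P'_1,\dots,P'_n]}\hat K$ such that $\partial H+H\partial$ is invertible.
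\end{enumerate}
\end{prop}
\begin{proof}
Add a short outer marking of weight $s_i$ to each row. We prove the statement over $S[s]$ and then set $s_i=1$. There is a positive grading in which the $s_i$ have small degree. In case (II), take the two long outer weights of degree just below $m$.

\emph{Step 1: the ideal $\mathcal I$.} A subscript $0$ will denote the fiber at $s=0$. There $P'=P_2'\cdots P_n'$, $b'=0$ and $e_i=Q_iP'_{i+1}\cdots P'_n$. We claim that $\mathcal I$ is MCM, and that $\mathcal I/s\mathcal I$ has a filtration with quotients
\[ \fd_i=(P,a,Q_i)\subset\Gamma_0[z]/P_i'\qquad(2\le i\le n). \]

Let $\Theta=(\Gamma[z]/P')/\mathcal I$, and write $x$ for the class of $z$. To present $\Theta$, start from the polynomial ring on all the variables and $x$. Eliminate two variables using $P(x)=0$ and $a(x)=b'(x)$. Next impose $e_1(x)=\dots=e_n(x)=0$, and call the resulting ring $\mathcal H$. The products $P'_{i+1}\cdots P'_n$ filter $\mathcal H_0$, and the quotients are the codimension two complete intersections $P_i'(x)=Q_i(x)=0$. By \eqref{eq:rec} and Cramer's rule, the $e_i$ are the maximal minors of an $(n-1)\times n$ matrix. By the Hilbert--Burch theorem, $\mathcal H$ is Cohen--Macaulay of codimension two.

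Over $\mathcal H$, both $ab-Q$ and $\tr M-\tr M'$ vanish at $x$, by \eqref{eq:rec}. So $\Theta$ is cut out of $\mathcal H$ by $(k-m-1)+(k-1)$ equations. Its expected dimension is thus one less than that of $\Gamma$. The same equations cut the $i$th quotient of $\mathcal H_0$ down to $(\Gamma_0[z]/P_i')/\fd_i$. This has the expected dimension, as $P$ and $Q_i$ are generically coprime. Hence the equations form a regular sequence on each quotient, and together with the $s_i$ they form one on $\mathcal H$. The claim follows.

\emph{Step 2: the complex.} Let $\cL_j$ be the reflexive hull of $\Lambda^j_\Gamma\mathcal I$. The differential is contraction with the functional $\res\colon\mathcal I\to\Gamma$ which takes the top coefficient of the remainder modulo $P'$. Its image is $\fx$, and (b) follows.

Put $g=L(P_1)\tilde h$. Then $\Gamma_0$ is the algebra of factorizations $g_{11}=P_1'\cdots P_n'$, and $\fd_i=(g_{21},Q_i)$. Away from the bad points of $g$, which have codimension $\ge3$, the $\fd_i$ are invertible. So there $\mathcal I$ is locally free over $\Gamma$, and the fiber of $\cL_j$ at $s=0$ is filtered by the modules
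\begin{equation}\label{eq:pieces}
\Lambda^{j_2}\fd_2\otimes\dots\otimes\Lambda^{j_n}\fd_n,\qquad j_2+\dots+j_n=j.
\end{equation}
By (E1), each is a summand of some $T_\theta(g)$, and hence admissible. Lemma~\ref{lem:lef} shows that $\cL_j$ is admissible.

\emph{Step 3: proof of (a).} Modulo $P'$, the bottom row of $M-M'_{11}$ is $(P,\,a'-\epsilon b)$. So the zero ideal of the first basis vector of $\cK$ is $(P,a'-\epsilon b)=(P,a-b')$. This ideal equals $\mathcal I$ wherever $P$, $\epsilon$ or $Q$ is a unit; in the last two cases run \eqref{eq:rec} forwards or backwards. The remaining locus has codimension $\ge2$. Taking determinants gives (a).

\emph{Step 4: proof of (c).} By (E1), the module \eqref{eq:pieces} lives on the algebra of factorizations $P_i'=P_i^+P_i^-$. It has the form
\[ \mathcal G\otimes_{\Z[P^-]}\Z[P_1',P_2^-,\dots,P_n^-],\qquad P^-=P_1'P_2^-\cdots P_n^-, \]
where $\mathcal G$ is a module over the algebra of factorizations $g_{11}=P^-\prod P_i^+$. If $j<k-m$, then $\deg P^-=k-j\ge N$. Deform the relation to
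\[ P_1'P_2^-\cdots P_n^-=P^-+\lambda z^{k-j-N}. \]
The underlying $S[\lambda]$-module is a sum of copies of $\mathcal G[\lambda]$. On it, $\prod P_i'=g_{11}+\lambda z^{k-N}+\text{lower terms}$. After tensoring with $\hat K$ we therefore have $\partial_\lambda^2=\partial^2+\lambda$. The derivative $H$ of $\partial_\lambda$ at $\lambda=0$ satisfies $\partial H+H\partial=1$.

Take the direct sum of these operators on $\cL_j\otimes\hat K$, using Lemma~\ref{lem:lef}. Then $\partial H+H\partial$ is unitriangular modulo $s$. By the graded Nakayama lemma it is invertible.
\end{proof}

\subsection{Generators and symmetries}

We return to the matrix $M$ of the grid, over $S=B[P_1,\dots,P_n]$. Its non-scalar locus has complement of codimension $\ge2$. To see this, fix $x$ and suppose that $M(x)$ is scalar. If no $q_j(x)$ vanishes, the other factors determine $L(P_1)D(q_1)L(P_2)$ at $x$ up to scale. They thus determine $P_1(x)$, $P_2(x)$ and $q_1(x)$. Otherwise $M(x)=0$, so two of the $q_j(x)$ vanish, and so does $\tr M(x)$. Either way we have three independent conditions.

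So $\cM(G)$ is the unique reflexive $S$-module extending $(\det\cK)^{-1}$. Hence $\cM(G)=\phi^\star\cL_{k-m}$, where $\phi$ replaces $h$ by the corresponding part of $M$. That part is a chain starting from size $0$, so $\cM(G)$ is free over $S$. By uniqueness, $\cM$ commutes with setting an additional weight equal to $1$, and with making a long $X$ short.

A \emph{state} is a function $\x\colon\{1,\dots,k\}\to\{1,\dots,n\}$ taking each value $m$ times. Its $\nu$th point is $\alpha_{\lceil\nu/m\rceil}\cap\beta_{\x(\nu)}$. Let $\inv(\x)$ be its number of inversions. Let $n_p(\x)$ be the number of its points northeast of the marking $p$, when the torus is cut so that $\alpha_1$ and $\beta_1$ are the bottom and left edges.

\begin{prop}\label{prop:free}
In case (I), $\cM(G)$ has an $S$-basis indexed by the states, in which $\x$ has degree $\inv(\x)+\sum_pn_p(\x)\deg U_p$. This holds for every grading, with $\inv(\x)$ counted in multiples of $\deg z$.
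\end{prop}
\begin{proof}
For $j=k-m$ there is only one module \eqref{eq:pieces}. Splitting all the $P_i'$ turns its pullback into $T_\theta(M)$, where $\theta_\nu$ counts the markings below $\alpha_{\lceil\nu/m\rceil}$. Compute the graded rank of $T_\theta(M)$ from \eqref{eq:D} and \eqref{eq:L}. The result is the stated sum over states, times the graded rank of the splitting algebras of all the $P_j$. The two splitting factors cancel.
\end{proof}

\begin{lemma}\label{lem:sym}
The module $\cM(G)$ is unchanged by cyclic permutations of the rows or columns, and by exchanging the roles of rows and columns. Reversing the order of the rows, or of the columns, replaces it by $\Hom_\Gamma(\cM(G),\Gamma)$.
\end{lemma}
\begin{proof}
We may work in codimension one. Write $M=M_1M_2$ with $M_1=L(P_1)D(q_1)$. Then $M_1$ maps the module $\cK$ of $M_2M_1$ to that of $M$, with cokernel $\Gamma[z]/(M'_{21},M'_{11},q_1)$. This is pulled back from a torsion module over the factorial ring $B[P_1',\dots,P_n']$. So its Fitting ideal is principal, and the two determinants are isomorphic.

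For the exchange, add a short marking $s_i$ in each square of the last column. The quotient of $\cK$ by its first basis vector is
\[ \Gamma[z]/(M_{21},\,M'_{21},\,M_{22}-M'_{11}). \]
It is symmetric in $M$ and $M'$, because their traces agree. It is torsion, because at $s=0$ its support lies where $M_{21}$ shares a root with $q_1\cdots q_{n-1}$. So both versions of $(\det\cK)^{-1}$ equal its Fitting ideal. Now set $s_i=1$.

Reversing the columns replaces $M$ by a conjugate of its transpose. For a $2\times2$ matrix of constant rank one, the cokernel of the transpose is dual to the cokernel. The statements about rows follow by the exchange.
\end{proof}

Suppose that the $X$ in the last column shares its column with $O$ and its row with $O'$. Give it the long weight $V_i+\delta$, with $\delta=\sum_{l<m}\delta_lz^l$. In $\Gamma$ we have
\begin{equation}\label{eq:xi}
w=[z^{-N}]\,\frac{\prod P_j}{\tr M}\cdot\frac{\tr M'}{\prod P_i'}=\sum_l\delta_l\xi_l ,
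\end{equation}
since the middle expression vanishes at $\delta=0$. Expanding to first order in $\delta$ gives
\[ \xi_l\equiv U_{O,m-1-l}-U_{O',m-1-l} \]
modulo $\delta$ and the coefficients of the $P_j$ and $P'_i$. Let $\cM_\delta$ be the module with this long weight. By Lemma~\ref{lem:tot},
\begin{equation}\label{eq:delta}
\cM_\delta\otimes K\otimes K(\delta;\xi)\simeq\cC_N(G).
\end{equation}

\begin{lemma}\label{lem:U}
If $O$ and $O'$ lie on the same component, then $U_{O,l}$ and $U_{O',l}$ are homotopic on $\cC_N(G)$. The homotopy type in Theorem~\ref{thm:main} does not depend on the choice of the $O_i$. The group $\HL_N$ is finitely generated.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:sym} and~\ref{lem:kn}(a), we may assume that $O$ and $O'$ are placed as above. On the left of \eqref{eq:delta}, all of $\bu,\bv,\delta,\xi$ are null-homotopic. This gives the first claim.

For the second, change one variable at a time. If $y,y'$ are homotopic on a complex $C$, then the cones of $Y-y$ and $Y-y'$ on $C[Y]$ are isomorphic. These cones are quasi-isomorphic to $C$, with $Y$ acting as $y$ and as $y'$ respectively. Finally, $\HL_N$ is finitely generated over a polynomial ring whose variables all act by zero.
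\end{proof}

\section{Invariance}\label{sec:inv}

By Cromwell's theorem \cite{Cr}, two grid diagrams of a link are related by cyclic permutations, commutations, and stabilizations or their inverses. A commutation exchanges two adjacent columns whose markings lie in four distinct rows and do not interleave, or does the same with rows. It suffices to stabilize at an $X$, replacing it by a $2\times2$ block containing two $X$'s and an $O$ \cite[Section 3]{MOST}. There are four types, according to the position of the $O$.

Cyclic permutations are handled by Lemmas~\ref{lem:sym} and~\ref{lem:kn}(a).

\subsection{Commutation invariance}

\begin{prop}\label{prop:comm}
If $G$ and $G'$ differ by a commutation, then $\cC_N(G)\simeq\cC_N(G')$.
\end{prop}
\begin{proof}
Consider a commutation of columns. After cyclic permutations these are columns $1$ and $2$, and in $G$ both markings of column $1$ lie below both markings of column $2$. In $M$, replace
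\[ D(q_1)L(P_2)D(q_2)=\begin{pmatrix}P_2&-q_2\\q_1&0\end{pmatrix} \]
by the universal matrix $h$ of size $m$ for these four markings, with $P=P_2$. Let $S$ be the resulting polynomial ring over $J_m$. Pulling back $\cL_{k-m}$ gives an admissible module $\tilde\cM$. The two diagrams correspond to the ideals
\[ I=(a-q_1,\,b-q_2),\qquad I'=(a-q_2,\,b-q_1), \]
each of codimension $m$ in $S$.

Let $\fd=(a,q_1)\subset S[z]/P$, and let $\res$ be the top coefficient modulo $P$. Define $f\in\fd$ and $\gamma\colon\fd\to S$ by
\[ f=q_1-a,\qquad \gamma(y)=\res\bigl(y(b-q_1)/q_1\bigr). \]
Then $\gamma(f)=[z^{m-1}](a+b-q_1-q_2)$. Put $E_j=\Hom_S(\Lambda^j\fd,\tilde\cM)$ for $0\le j\le m$. These modules are MCM, by (E1) and Proposition~\ref{prop:CM}. Wedging with $f$ and contracting with $\gamma$ induce differentials $d_-$ and $d_+$ on $E=\bigoplus E_j$, and $(d_-+d_+)^2=\gamma(f)$.

Contraction with the functionals $\res(z^ly)$ and $\res(z^lyb/q_1)$ shows that $I$ is null-homotopic for $d_-$. Wedging with $z^lq_1$ and $z^la$ shows that $I'$ is null-homotopic for $d_+$. By Lemma~\ref{lem:acyc}, the two complexes resolve MCM modules over $S/I$ and $S/I'$.

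In codimension one these modules are the restrictions of $\tilde\cM$ and of $\tilde\cM\otimes(\det\fd)^{-1}$. Indeed, they are quotients of those restrictions, and agree with them generically. The quotient rings are factorial, so $\det\fd$ restricts trivially. The two modules are therefore $\cM(G)$ and $\cM(G')$.

Now specialize the $X$ weights to the $V_i$. Exactness is preserved, since all modules are flat over $B$. As in \eqref{eq:trace}, $w$ acts on $E$ as $\gamma(f)$. So $(E,d_-+d_+)\otimes K$ is a complex. By Lemma~\ref{lem:tot} it is quasi-isomorphic to both $\cC_N(G)$ and $\cC_N(G')$.

For rows, use the exchange in Lemma~\ref{lem:sym}. Then $w$ acts as $-\gamma(f)$, and we take $d_--d_+$.
\end{proof}

\subsection{Stabilization invariance}

For $N=2$, the stabilization map of \cite{MOST} counts domains of arbitrary complexity. We do not write down such a map. We show instead that both diagrams give resolutions of the same object.

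\begin{prop}\label{prop:stab}
If $G'$ is a stabilization of $G$ at an $X$, then $\cC_N(G')\simeq\cC_N(G)$ over the ring of weights of $G$.
\end{prop}
\begin{proof}
Suppose first that the new $O$ is in the southeast corner of the block. Put the old $X$, of weight $V$, in the first row and last column of $G$. Then $G'$ has a new first row and a new last column. They meet in the new $O$, whose weight we call $U$. Give the $X$ in the new row the weight $V$, and the $X$ in the new column the long weight $V+\delta$. List the vertical circles of $G'$ as $P_1,\dots,P_n,P_*$, and the horizontal ones as $P_1',P_*',P_2',\dots,P_n'$.

Apply Proposition~\ref{prop:res} to $G$ in case (I) and to $G'$ in case (II). Both use the same ring $J=J_{k-m}$; within the first row of $G$ we order the $X$ first. The two matrices are
\[ L(P_1)\,h\qquad\text{and}\qquad L(P_1)\,h\,L(P_*)\,D\bigl(U(V+\delta)\bigr). \]
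Call the complexes $\cL$ and $\cL'$, over the rings $\Gamma$ and $\Gamma'$. Below, $P,a,b,c$ are the entries of $h$. The corresponding entries of $D(q_1')L(P_2')\cdots D(q_n')$ for $G$ are $P',a',b',c'$.

\emph{Step 1: the two quotients.} For $G$, the ideal $\fx$ says that
\begin{equation}\label{eq:X}
P=P',\qquad a=b',\qquad b=a',\qquad P_1=P_1'.
\end{equation}
So $\Gamma/\fx=B[P_1',\dots,P_n']$, which has codimension $k-m$.

For $G'$, we have $e_2=VP'-(V+\delta)P$ and $e_3=a'-P_*'P$. The polynomial $e_2$ has degree less than that of $e_1$, so it vanishes in $\Gamma'/\fx'$. Its top $m$ coefficients give $\delta=0$. Then $e_1=P_*'P'-a'$, and the remainder of $e_3$ is $P_*'(P'-P)$. So $P=P'$.

The first generator of $\mathcal I$ now gives $PP_*-b=P'P_*'-a'$. Hence $P_*=P_*'$ and $b=a'$. The second gives $(a-b')P_*=c-c'$. Together with $ab-Pc=a'b'-P'c'$, this yields $(a-b')(PP_*-b)=0$, so $a=b'$. Equality of the traces gives $P_1=P_1'$. Conversely these relations kill $\fx'$, by \eqref{eq:rec}. Thus
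\begin{equation}\label{eq:XX}
\Gamma'/\fx'=(\Gamma/\fx)[P_*,U]
\end{equation}
as $J$-algebras. This has codimension $k$, the length of $\cL'$.

Let $F$ be an admissible $J$-module. By Proposition~\ref{prop:CM} and Lemma~\ref{lem:acyc}, $\Hom_J(F,\cL)$ resolves an MCM module over $\Gamma/\fx$. That module maps to $\Hom_J(F,\Gamma/\fx)$. The map is an isomorphism away from the special points, which have codimension $\ge2$ in $\operatorname{Spec}\Gamma/\fx$. So it is an isomorphism. In the same way, $\Hom_J(F,\cL')$ resolves $\Hom_J(F,\Gamma'/\fx')$.

\emph{Step 2: two factorizations.} Adjoin $P_2,\dots,P_n$ as independent generic polynomials, and put $\hat J=J[P_2,\dots,P_n]$. On $\Gamma[P_2,\dots,P_n]$, the element $w$ equals
\[ w_0=[z^{-N}]\frac{P_2\cdots P_n}P+[z^{k-N}](a+b)-[z^{m-1}]\sum_iq_i'\ \in\hat J . \]
Form the Koszul factorization $K'$ of $G'$ by pairing $P_*$ with $P_*'$ and listing this pair first. Lemma~\ref{lem:kn}(a) allows this. Then $K'=K(\bu_*;-\bv_*)\otimes K$. As in \eqref{eq:xi}, the element $w$ of $G'$ equals $w_0+\sum\delta_l\xi_l$. At $\delta=0$, the $\xi_l$ are unitriangular affine functions of the coefficients of $U$. So
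\[ \cP=\cL_{k-m}\otimes K,\qquad \cP'=\cL'_k\otimes K'\otimes K(\delta;\xi) \]
are both factorizations of $-w_0$ over $\hat J$.

\emph{Step 3: comparison.} Call a factorization of $-w_0$ \emph{cofibrant} if its underlying module is a summand of a possibly infinite sum of modules $T_\theta\otimes\hat J$. Both $\cP$ and $\cP'$ are cofibrant. Call a map a \emph{weak equivalence} if $\Hom_{\hat J}(\mathcal Q,-)$ turns it into a quasi-isomorphism for every cofibrant $\mathcal Q$. We claim that
\[ \cP\longleftarrow\cL\otimes K\longrightarrow(\Gamma/\fx)\otimes K \]
are weak equivalences. For the right arrow, use Step 1 and Lemma~\ref{lem:tot}. The left arrow is split as a map of modules, and its kernel is filtered by the $\cL_j\otimes K$ with $j<k-m$. By Proposition~\ref{prop:res}(c), each of these has a null-homotopic automorphism, so it is contractible.

The same argument connects $\cP'$ to $(\Gamma'/\fx')\otimes K'\otimes K(\delta;\xi)$. The last factor only adds terms to $\partial H+H\partial$ which raise its exterior degree, so invertibility is unaffected.

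On the ring \eqref{eq:XX} we have $\bu_*=\delta=0$, while $\bv_*$ and $\xi$ are coordinates over the remaining variables. By Lemma~\ref{lem:tot}, setting them to zero is a weak equivalence onto $(\Gamma/\fx)\otimes K$. Thus $\cP$ and $\cP'$ represent the same functor on the homotopy category of cofibrant factorizations. They are therefore homotopy equivalent over $\hat J$.

Now apply $\phi^\star$, where $\phi$ sends $h$ to $D(q_1)L(P_2)\cdots L(P_n)D(q_n)$, and specialize the $X$ weights. This turns $\cP$ into $\cC_N(G)$. It turns $\cP'$ into the left side of \eqref{eq:delta} for $G'$, which is equivalent to $\cC_N(G')$.

\emph{Step 4: the other types.} The sequences $\bu,\bv,\delta,\xi$ for $G'$ are coordinates over the ring of weights of $G$. So we have shown that $\cM(G)$ and $\cM_\delta(G')$ have the same reduction, in the sense of Lemma~\ref{lem:kn}. By part (b) of that lemma, so do their duals. By Lemma~\ref{lem:sym}, the proposition holds for all reflections of the pair $(G,G')$ in the two axes. These give the other three types.
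\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:U}, we may assume at each move that no $O_i$ is created or removed. The theorem then follows from Cromwell's theorem, cyclic invariance, and Propositions~\ref{prop:comm} and~\ref{prop:stab}.
\end{proof}

\section{Rectangles and signs}\label{sec:two}

Recall that a sign assignment \cite{MOST} is a function from empty rectangles to $\{\pm1\}$ with three properties. The two decompositions of a domain into two rectangles have opposite products of signs. A thin horizontal annulus has product $+1$. A thin vertical annulus has product $-1$. All sign assignments give isomorphic complexes $C^-(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $m=1$, so that the states are the usual generators. Add a marking to each empty square. A monomial $U^E$ in $B$ is then a two-chain $E\ge0$. The factorization $\cM\otimes K$ satisfies
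\begin{equation}\label{eq:annuli}
\partial^2=\sum_iq_i'-\sum_jq_j .
\end{equation}
It is graded by the group generated by the squares and $\deg z$, in which every row and every column equals $2\deg z$.

By Proposition~\ref{prop:free}, distinct states have degrees which differ even modulo $\deg z$. So when all weights are set to zero, $\cM$ splits into one summand $\Z[P_1,\dots,P_n]$ for each state. On a summand $\prod P'_i=\prod P_j$, so the $P_i'$ act as a permutation of the $P_j$. By Lemma~\ref{lem:kn}(a) we may pair the variables of $K$ by this permutation. No shift in degree occurs, since all generators of $K$ have degree $0$ when $N=2$. By Lemma~\ref{lem:tot}, the summand contributes one copy of $\Z$ to the homology, in the degree of its state. Gaussian elimination now replaces $\cM\otimes K$ by a factorization which is free over $B$ on the states.

Suppose that $U^E\y$ occurs in $\partial\x$. The chain $E_0=\sum_p(n_p(\x)-n_p(\y))\,p$ is a domain from $\x$ to $\y$, of Maslov index $\inv(\y)-\inv(\x)$. Comparing degrees, $E$ differs from $E_0$ by rows and columns, and has Maslov index one. A nonnegative domain of index one is an empty rectangle \cite{MOS}. Hence
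\[ \partial\x=\sum_\y\sum_r\mathcal S(r)\,U^r\y, \]
summed over the empty rectangles $r$ from $\x$ to $\y$, for some integers $\mathcal S(r)$.

Equation \eqref{eq:annuli} says that $\mathcal S$ satisfies the three product rules. In particular $\mathcal S(r)=\pm1$ when $r$ has width one. Any wider $r$ occurs in a relation $r_1*r=r_2*r_3$, with $r_1,r_3$ of width one and $r_2$ narrower than $r$ \cite{MOST}. By induction $\mathcal S$ takes values in $\{\pm1\}$, so it is a sign assignment. Setting all weights other than those of the $O$'s equal to $1$ gives $C^-(G)$.
\end{proof}

\section{Relation to the colored Alexander invariants}\label{sec:ado}

Put $\qq=e^{\pi i/N}$ and $\zeta=\qq^2$. For a finitely generated group $H$ graded by $\deg$ and $A$, define
\[ \chi(H)=\sum_{d,A}\qq^{2d}\,t_1^{A_1}\cdots t_\ell^{A_\ell}\operatorname{rank}H_{d,A}. \]
A shift by $N/2$ in $d$ changes the sign, so this is an Euler characteristic.

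We use the unrolled quantum group of $\mathfrak{sl}_2$ with the conventions of \cite{CGP}. Thus
\[ \Delta E=1\otimes E+E\otimes\mathsf K,\qquad \Delta F=\mathsf K^{-1}\otimes F+F\otimes1,\qquad [E,F]=\frac{\mathsf K-\mathsf K^{-1}}{\qq-\qq^{-1}}, \]
with $\mathsf K=\qq^H$ and $E^N=F^N=0$. Let $W_\alpha$ be the $N$-dimensional module of highest weight $\alpha+m$. For generic $\alpha$ its dual is $W_{-\alpha}$. If $v$ is a highest weight vector of weight $\lambda$, the braiding sends $v\otimes y$ to $\qq^{\lambda H/2}y\otimes v$.

Color the $i$th component by $W_{\alpha_i}$; in this section $\alpha_i$ is a complex parameter. Cutting the first component open gives a scalar $\langle\vec L\rangle_N$. The invariant of \cite{ADO} is $\langle\vec L\rangle_N/\kappa(t_1)$, up to normalization, where
\[ t_i=\qq^{2\alpha_i+2m},\qquad \kappa(t)=\prod_{d=0}^{N-2}(t-\zeta^d). \]
Of the two mirror-image conventions for crossings, we use the one fixed in the proof below. We write $\doteq$ for equality up to a factor $\pm\qq^{f(\alpha)}$, with $f$ a real polynomial. This absorbs framings and grading shifts.

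\begin{theorem}\label{thm:ado}
We have $\chi(\HL_N(\vec L))\doteq\kappa(t_2)\cdots\kappa(t_\ell)\,\langle\vec L\rangle_N$.
\end{theorem}
\begin{proof}
Let $\tilde C$ be $\cC_N(G)$ with all weights set to zero, and let $\tilde\chi$ be the Euler characteristic of its homology. Suppose the $i$th component has $n_i$ markings $O$. By Lemma~\ref{lem:U},
\begin{equation}\label{eq:tilde}
\tilde\chi\doteq\chi(\HL_N)\prod_i\kappa(t_i)^{n_i-1}.
\end{equation}

\emph{A state sum.} The Hilbert series of $\tilde C$, in a variable $Y$, differs from that of its homology by $1+Y^{N/2}$ times the series of a finitely generated $\Z[P_1,\dots,P_n]$-module. The variables have degrees $1,\dots,m$, so that series has no pole at $Y^{1/2}=\qq$. We may therefore compute $\tilde\chi$ by evaluating the series of $\tilde C$ there. The factors $1+Y^{d-N/2}$ from $K$ cancel the denominators $1-Y^d$. What remains is the sum over the basis of Proposition~\ref{prop:free}.

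Put $\tau_X=t_i$ and $\tau_O=\zeta^{2m}t_i^{-1}$ on the $i$th component. Let $c_{ij}$ be the product of the $\tau_p$ over the markings in rows $<i$ and columns $<j$. Introduce variables with $y_j^N=0$ and $y_jy_{j'}=\zeta y_{j'}y_j$ for $j>j'$. With $f_i=\sum_jc_{ij}y_j$, the state sum says
\begin{equation}\label{eq:qdet}
f_1^m\cdots f_n^m\doteq\tilde\chi\;y_1^m\cdots y_n^m .
\end{equation}
Here $f_1=\sum y_j$ and $f_1^N=0$. So for a monomial $\mu$ of degree $|\mu|$ in $y_2,\dots,y_n$,
\begin{equation}\label{eq:mu}
f_1^m\mu f_i=f_1^m\sum_{j\ge2}\bigl(c_{ij}\,\mu y_j-\zeta^{|\mu|}y_j\mu\bigr).
\end{equation}
For the $2\times2$ unknot this gives $\tilde\chi\doteq\kappa(t)$.

\emph{The quantum invariant.} Assign $W_{\alpha_i}$ to each $X$ and $W_{-\alpha_i}$ to each $O$ of the $i$th component. The highest weights $\lambda_p$ then satisfy $\qq^{2\lambda_p}=\tau_p$. Order tensor factors by decreasing column.

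Build a vector $\Psi$ one row at a time. Create the highest weight vectors $v\otimes v'$ of the two markings of the row on the left, and braid them over the existing factors into their places. Then apply $F^m$, except after the last row. The vector $F^m(v\otimes v')$ is invariant, so it is a multiple of a cup. Hence $\Psi$ is the value of a stack of arcs, one for each row, with the last arc left open. Capping off the columns would give the arc presentation of the link. This fixes our convention.

Let $E_j$ be the action of $E$ on the factors in columns $<j$, and let $v^*$ be the highest weight covector. Then $v^*E_2^m\cdots E_n^m$ is a product of multiples of caps on the first $n-1$ columns, times the highest weight covector on the last column. Put $(d)=1+\dots+\zeta^{d-1}$, and define
\[ \Phi(\psi)=\sum_{0\le d_j\le m}\frac{v^*E_2^{d_2}\cdots E_n^{d_n}\psi}{(d_2)!\cdots(d_n)!}\;f_1^my_2^{d_2}\cdots y_n^{d_n}. \]
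Inserting a highest weight vector commutes with every $E_j$, so it changes $\Phi$ only by a power of $\qq$.

Next suppose that the rows $<i$ are present. We have $[E_j,F]=\mathsf K^{-1}(\mathsf K_j^2-1)/(\qq-\qq^{-1})$, where $\mathsf K_j$ acts on the same factors as $E_j$. With $d$ of the operators $E$ to its left, this commutator contributes $(c_{ij}\zeta^{-d}-\zeta^d)/(\qq-\qq^{-1})$, up to a fixed power of $\qq$. Sum over the $d_j$ copies of $E_j$, and compare with \eqref{eq:mu}. For weight vectors $\psi$ this gives
\[ (\qq-\qq^{-1})\,\Phi(F\psi)\doteq\Phi(\psi)f_i . \]
By \eqref{eq:qdet}, it follows that $\tilde\chi\doteq\gamma^{n-1}v^*E_2^m\cdots E_n^m\Psi$, where $\gamma$ depends only on $N$. Absorb $\gamma$ into the caps.

So the tangle from the last row to the last column multiplies $v\otimes v'$ by $\tilde\chi$, up to $\doteq$. It commutes with $F^m$, so it multiplies the cup by the same number. Arrange that the last row and column belong to the first component. On the $i$th component, let $\kappa_i$ be the factor by which one of our cups and one of our caps together differ from the standard ones. Up to $\doteq$ this does not depend on their orientations, because braiding $v\otimes v'$ only gives a power of $\qq$. Then
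\[ \tilde\chi\doteq\kappa_1^{-1}\prod_i\kappa_i^{n_i}\,\langle\vec L\rangle_N . \]
The $2\times2$ unknot shows that $\kappa_i\doteq\kappa(t_i)$. Now compare with \eqref{eq:tilde}.
\end{proof}

\begin{remark}\label{rem:abs}
Setting $V_i=1$ erases the $X$'s. So the homology of $C_N^-(G)$ is that of a diagram of the unknot with the same $O$'s, and it is nonzero by Theorem~\ref{thm:ado}. We normalize $\deg$ so that this homology begins in degree $0$. We normalize each $A_i$ so that its extreme values on $\HL_N$ are opposite. This removes the shifts from Theorem~\ref{thm:main}. For $N=2$ it gives the gradings of \cite{MOST}, by the computation of the total homology and the symmetry proved there.
\end{remark}

\begin{remark}\label{rem:example}
For suitable chiralities, the alternating knots $7_4$ and $9_2$ have the same Alexander polynomial and signature. So they have the same knot Floer homology \cite{OSalt}. The module of highest weight $1$ has the two-dimensional representation as a quotient. Hence, for a knot, $|\chi(\HL_N)|$ at $t=\zeta$ is the absolute value of the Jones polynomial at $\zeta$. The Jones polynomials of our two knots have breadths $7$ and $9$. Their absolute values therefore agree at only finitely many points of the unit circle. So $\HL_N$ distinguishes $7_4$ from $9_2$ for all but finitely many $N$.
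\end{remark}

\end{document}
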